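\documentclass[prb,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm,braket}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Qf}{Q_{\rm f}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{A class of spin chains with no quasi-local conservation law besides the energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strong coupling expansions produce operators that almost commute with a non-integrable Hamiltonian, and it has been suggested that they approximate an exact quasi-local conservation law. We show that this is false in general. We consider the XX chain in a magnetic field $\Delta/2$, perturbed by a weak finite-range interaction that acts next to three consecutive up spins. For almost every such interaction and almost every $\Delta\geq 6$, we prove that the Hamiltonian is the only quasi-local conserved operator. The result covers exponential tails with any decay length, as well as power-law tails with exponent larger than four, and does not assume translation invariance of the charge. The proof rests on a positive commutator estimate that is uniform in the number of particles and yields a complete scattering theory.
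\end{abstract}
\maketitle

The stationary states of an isolated quantum system depend on which operators its dynamics conserves. In the XXZ chain the strictly local charges do not suffice, and quasi-local ones, whose densities have decaying tails, must be included~\cite{GGE}. To show that a chain conserves nothing but its energy, one therefore has to exclude quasi-local charges too.

Fagotti~\cite{Fagotti} gave a reason to doubt that this can be done at strong coupling. He considered local Hamiltonians
\be\label{eq:class}
H=\Delta H_I+G+F+F^\dag\,,\qquad [H_I,G]=0\,,\qquad [H_I,F]=F\,,
\ee
and constructed the first orders of a series $Q=G+O(\Delta^{-1})$ that formally commutes with $H$. He conjectured that the truncations approximate a conservation law, and found numerical indications that it could be quasi-local even in non-integrable models (see also \cite{LM}). Abanin, De Roeck, Ho and Huveneers~\cite{ADHH} later proved that operators of this kind are quasi-conserved for times $\exp(c\Delta/\log^3\Delta)$. For on-site $H_I$, Gallone~\cite{Gallone} improved this to $\exp(c\Delta)$. These results bound the commutator from above and leave open whether it can be made zero.

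In the opposite direction, Shiraishi~\cite{Shiraishi} proved that the XYZ chain in a field has no nontrivial strictly local charge, and Chiba~\cite{Chiba} did the same for the mixed-field Ising chain. De Roeck, Hannani and Mehta~\cite{DHM} extended the conclusion to almost every finite-range spin-$1/2$ chain. Shiraishi's method starts from the longest term of the charge, which a quasi-local operator does not have. The quasi-local problem is discussed in preliminary form in Appendix A of \cite{ST} and is stated as open in \cite{DHM}.

Here we determine all the quasi-local charges for a family of chains that contains Hamiltonians of the form \eqref{eq:class} with arbitrarily large $\Delta$. Generically there is only the energy. We are not aware of an earlier Hamiltonian spin chain for which exponentially localised charges have been excluded.

The proof combines two known ideas. One is that conservation laws constrain the scattering matrix~\cite{CM,Parke,ZS}. The other is that a bounded observable that grows monotonically in time implies asymptotic completeness, as in the work of Kato and Lavine~\cite{Kato,Lavine}. The main new ingredient is such an observable for a lattice model in which the particle number is neither bounded nor conserved. It is a relative of the interaction Morawetz functional~\cite{CKSTT}. As in \cite{DHM}, analyticity in the couplings is used to obtain a statement about almost every model.

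\paragraph{Locality.}
We work on the infinite spin-$1/2$ chain. We call an operator \emph{quasi-local} if it is a formal sum over finite intervals
\be\label{eq:ql}
Q=\sum_I q_I\,,\qquad \|q_I\|\leq c\,|I|^{-s}\quad\text{for some $c$ and some $s>4$}\,,
\ee
where $q_I$ acts on $I$ and $\|\cdot\|$ is the operator norm. The exponentially localised operators of \cite{Fagotti} have this form, whatever their typical range: one writes the density as a telescopic sum of its restrictions to growing intervals.

Two sums are identified if every nontrivial Pauli string has the same total coefficient in both, so constants are ignored. $Q$ is a \emph{charge} if $\sum_I[H,q_I]=0$ in this sense. Taking real and imaginary parts, we may assume that the $q_I$ are Hermitian.

We set $n_\ell=\sigma^+_\ell\sigma^-_\ell$ and $N=\sum_\ell n_\ell$. A \emph{monomial} is a product over finitely many sites of factors chosen from $\{1,\sigma^+_\ell,\sigma^-_\ell,n_\ell\}$. The monomials form a basis of the local operators.

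\paragraph{The class of models.}
Let $w$ be a Hermitian operator on the sites $-r,\dots,-1$, with $r$ arbitrary, and let $w_\ell$ be its translate by $\ell$. We consider $H=\Hf+W$, with
\be\label{eq:H}
\Hf=\frac{\Delta}{2}N+\sum_\ell\bigl(\sigma^+_{\ell+1}\sigma^-_\ell+\sigma^+_\ell\sigma^-_{\ell+1}\bigr)\,,\qquad
W=\sum_\ell w_\ell\, n_\ell n_{\ell+1}n_{\ell+2}\,.
\ee
Let $g$ be the sum of the absolute values of the coefficients of $w$ in the monomial basis. Throughout we assume
\be\label{eq:range}
\Delta\geq 6\,,\qquad g<1/200\,.
\ee
The simplest example is
\be\label{eq:ex}
w=\lambda+\gamma\,(\sigma^+_{-2}\sigma^+_{-1}+\sigma^-_{-2}\sigma^-_{-1})\,,\qquad g=|\lambda|+2|\gamma|\,.
\ee
Then $W=\lambda V+\gamma(U+U^\dag)$, where
\be
V=\sum_\ell n_\ell n_{\ell+1}n_{\ell+2}\,,\qquad U=\sum_\ell\sigma^+_{\ell-2}\sigma^+_{\ell-1}n_\ell n_{\ell+1}n_{\ell+2}\,.
\ee
This model has the form \eqref{eq:class}, with $H_I=N/2$, $F=\gamma U$, and $G$ equal to the hopping term plus $\lambda V$.

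\paragraph{Conservation laws.}
Let $\ket{\emptyset}$ be the state with all spins down. We prove two statements.

\begin{theorem}\label{th:1}
If $w\ket{\emptyset}\neq0$, the quasi-local charges of $H$ form a space of dimension at most two. If in addition $w$ commutes with $N$, this space is spanned by $H$ and $N$.
\end{theorem}

\begin{theorem}\label{th:2}
Let $\mathcal W$ be any finite-dimensional real vector space of operators $w$ that contains the family \eqref{eq:ex}, and let $\mathcal B\subset\mathcal W$ be the ball $g<1/200$. For almost every $\Delta\geq6$, and for all $w\in\mathcal B$ outside the zero set of a nonzero real-analytic function, every quasi-local charge is a multiple of $H$. Moreover, for almost every fixed $w\in\mathcal B$, this conclusion holds for almost every $\Delta\geq 6$.
\end{theorem}

One may take for $\mathcal W$ the plane \eqref{eq:ex} itself, or all the Hermitian operators on $r\geq2$ sites.

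\paragraph{Particles and gaps.}
We use the Hilbert space spanned by the states $\ket{X}$, where $X$ is the finite set of positions of the up spins, which we call particles. In the sector $N=n$ we label them \emph{from the right}, $x_1>\dots>x_n$, and define the gaps $d_j=x_j-x_{j+1}-1$. We need the projectors
\be
P_j=[\,d_j=0\,]\,,\qquad C_j=[\,d_j+d_{j+1}=0\,]\,,\qquad C'_j=[\,d_j+d_{j+1}\leq1\,]\,,
\ee
which are set to zero when the gaps involved do not exist. Let $\Pi$ project on the configurations in which some $C_j$ equals one, and define $\Pi'$ in the same way from the $C'_j$.

We can write $W=\sum_jW_j$, where $W_j$ applies $w_{x_{j+2}}$ if the particles $j$, $j+1$, $j+2$ are adjacent and is zero otherwise. Since $W_j$ acts to the left of these particles, it changes neither their positions nor their labels. Hence $W_j=C_jW_jC_j$ and $\|W_j\|\leq g$, so that
\be\label{eq:Wform}
|\braket{\psi'|W\psi}|\leq g\sum_j\|C_j\psi'\|\,\|C_j\psi\|\leq g\,\|N^{1/2}\Pi\psi'\|\,\|N^{1/2}\Pi\psi\|\,.
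\ee
Each monomial shifts $N$ by a fixed amount, so we also have $\|(H-\frac{\Delta}{2}N)\psi\|\leq(2+g)\|N\psi\|$. Thus $H$ is self-adjoint on the domain $D(N)$ of $N$, and
\be\label{eq:HN}
(1-g)N\leq H\leq\Delta N\,,\qquad (1-g)\|N\psi\|\leq\|H\psi\|\leq\Delta\|N\psi\|\,.
\ee

\paragraph{A monotone observable.}
Let $R_j$ move particle $j$ one site to the right, giving zero if that site is occupied. The hopping term is $\sum_j(R_j+R_j^\dag)$, and $v_j=i(R_j^\dag-R_j)$ is the velocity of particle $j$. Define
\be
A=\sum_{j\geq1}2^{-j}v_j\,,\qquad Y=\sum_{j\geq1}2^{-j}C'_j\,.
\ee
The operator $A$ commutes with $N$, and $\|A\|\leq2$. It tends to grow because a collision passes velocity to the right, where the weights are larger.

\begin{lemma}\label{l:1}
As quadratic forms on $D(N)$, $\ i[H,A]\geq Y/32$.
\end{lemma}

\begin{proof}
In the sector $N=n$ we use the coordinates $d_0=-x_1,d_1,\dots,d_{n-1}$. Let $a_j$ lower $d_j$ by one, and put $a_n=1$ and $P_0=P_n=0$. Then $a_ja_j^\dag=1$, $a_j^\dag a_j=1-P_j$, and $R_j=a_{j-1}a_j^\dag$. With $u_j=a_{j-1}a_{j+1}^\dag$ we find
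\be
[R_j^\dag,R_j]=P_j-P_{j-1}\,,\qquad [R_{j+1},R_j]=P_ju_j\,.
\ee
Furthermore $R_j$ commutes with $R_i^\dag$ for $i\neq j$, and with $R_i$ for $|i-j|>1$. Therefore $i[\Hf,v_j]=f_j-f_{j-1}$, where $f_j=P_j(2+u_j+u_j^\dag)$ and $f_0=f_n=0$. Summing over $j$,
\be\label{eq:free}
i[\Hf,A]=\frac12\sum_j2^{-j}f_j\,.
\ee

Let $\xi=P_j\psi$. Since $u_j^\dag u_j=1-P_{j-1}$ and $u_ju_j^\dag=1-P_{j+1}$,
\be\label{eq:f}
\braket{\psi|f_j\psi}=\|(1+u_j)\xi\|^2+\|P_{j-1}\xi\|^2=\|(1+u_j^\dag)\xi\|^2+\|P_{j+1}\xi\|^2\,.
\ee
In particular $f_j\geq C_j\geq0$. The component of $\xi$ with $d_{j+1}=1$ has norm
\be
\|P_{j+1}u_j^\dag\xi\|\leq\|(1+u_j^\dag)\xi\|+\|P_{j+1}\xi\|\,.
\ee
Hence $[\,d_j=0,\,d_{j+1}=1\,]\leq2f_j$. The first expression in \eqref{eq:f}, taken at $j+1$, gives in the same way $[\,d_j=1,\,d_{j+1}=0\,]\leq2f_{j+1}$. Adding the three bounds, $C'_j\leq3f_j+2f_{j+1}$. Thus $Y\leq7\sum_j2^{-j}f_j$, and \eqref{eq:free} yields $i[\Hf,A]\geq Y/14$.

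The operator $W_j$ commutes with $v_i$ for $i<j$. Indeed, both leave $x_j,x_{j+1},x_{j+2}$ fixed, and they act on opposite sides of these sites. The remaining part $A_j=\sum_{i\geq j}2^{-i}v_i$ has norm at most $2^{2-j}$. One hop changes $d_j+d_{j+1}$ by at most one, so $C_jA_j=C_jA_jC'_j$. It follows that
\be
|\braket{\psi|[W_j,A]\psi}|\leq2g\,\|C_j\psi\|\,\|C_jA_j\psi\|\leq8g\,2^{-j}\braket{\psi|C'_j\psi}\,.
\ee
Therefore $i[H,A]\geq(\frac1{14}-8g)Y\geq Y/32$.
\end{proof}

\paragraph{Scattering states.}
Integrating Lemma~\ref{l:1} along the time evolution gives
\be\label{eq:smooth}
\int_{-\infty}^\infty \mathrm dt\,\|Y^{1/2}e^{-iHt}\psi\|^2\leq128\,\|\psi\|^2\,.
\ee
The same bound holds for $\Hf$, which is the case $w=0$. We write $\phi_t=e^{-i\Hf t}\phi$.

\begin{lemma}\label{l:2}
The strong limits $\Omega_\pm=\lim_{t\to\pm\infty}e^{iHt}e^{-i\Hf t}$ exist and are unitary.
\end{lemma}

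\begin{proof}
Let $\psi\in D(N)$ and let $\phi$ have at most $n$ particles. Only $j\leq n$ contributes to \eqref{eq:Wform}, so
\be
\Bigl|\frac{\mathrm d}{\mathrm dt}\braket{e^{-iHt}\psi|\phi_t}\Bigr|\leq g\,2^n\,\|Y^{1/2}e^{-iHt}\psi\|\,\|Y^{1/2}\phi_t\|\,.
\ee
We integrate between two large times and use the Cauchy-Schwarz inequality and \eqref{eq:smooth}. Taking the supremum over unit vectors $\psi$ shows that $e^{iHt}\phi_t$ converges, so $\Omega_\pm$ exist. Taking instead the supremum over unit vectors $\phi$ shows that the part of $e^{i\Hf t}e^{-iHt}\psi$ with $N\leq n$ converges. By \eqref{eq:HN}, the rest has norm at most $2\|H\psi\|/n$ at all times. Hence $e^{i\Hf t}e^{-iHt}$ converges strongly as well, and its limits are the inverses of $\Omega_\pm$.
\end{proof}

Every state thus breaks up into free particles, and there are no bound states of any size. We have $H\Omega_\pm=\Omega_\pm\Hf$, and the scattering matrix $S=\Omega_+^\dag\Omega_-$ commutes with $\Hf$.

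By the Jordan-Wigner transformation, $\Hf$ describes free fermions with energy $\varepsilon(k)=\Delta/2+2\cos k$. Let $\mathcal D_n$ be the space of smooth antisymmetric wave functions $\phi(k_1,\dots,k_n)$ with compact support in the region where the velocities $\varepsilon'(k_a)$ are all different. The span $\mathcal D$ of these spaces, with the vacuum included, is dense.

For $\phi\in\mathcal D$, the probability that two particles of $\phi_t$ are within a fixed distance decays faster than any power of $t$. To see this, fix $x_a-x_b$, integrate by parts along $\partial_{k_a}-\partial_{k_b}$, and apply Plancherel's theorem to the other coordinates. In particular
\be
\phi[E]=\int\mathrm dt\,e^{iEt}\,\Pi\phi_t
\ee
is well defined. It is bounded and has compact support in $E$. The next lemma is proved in Sec.~\ref{s:A} of the Supplemental material.

\begin{lemma}\label{l:3}
Let $T(z)=W-W(H-z)^{-1}W$. Between sectors of fixed particle number, $T(E+i\eta)$ is bounded uniformly for $\eta>0$ and $E$ in a bounded set. For $\phi,\phi'\in\mathcal D$,
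\be\label{eq:S}
\braket{\phi'|(S-1)\phi}=-\frac{i}{2\pi}\lim_{\eta\to0^+}\int\mathrm dE\,\braket{\phi'[E]\,|\,T(E+i\eta)\,\phi[E]}\,.
\ee
This matrix element is real-analytic in $w\in\mathcal B$, and derivatives with respect to $w$ commute with the limit $\eta\to0^+$.
\end{lemma}

\paragraph{The symbol of a charge.}
A charge can be evaluated at very late or very early times. The particles are then far apart and contribute independently. This leads to the following lemma, proved in Sec.~\ref{s:B}.

\begin{lemma}\label{l:4}
Let $Q$ be a quasi-local charge. There is a real periodic $C^1$ function $q(k)$ such that, as quadratic forms on $D(N^{1/2})$,
\be\label{eq:QQ}
Q=\Omega_+\Qf\,\Omega_+^\dag=\Omega_-\Qf\,\Omega_-^\dag\,,
\ee
where $\Qf$ multiplies a wave function by $\sum_aq(k_a)$. If $q=0$, then $Q=0$.
\end{lemma}

We call $q$ the \emph{symbol} of $Q$. It is the restriction of $Q$ to the one-particle sector, and the symbol of $H$ is $\varepsilon$. Each spectral subspace $\Hf\leq E$ is invariant under $S$, and $\Qf$ is bounded on it. Equation~\eqref{eq:QQ} therefore implies that $S$ commutes with the spectral projections of $\Qf$.

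\paragraph{Three-particle collisions.}
We now prove Theorem~\ref{th:1}. In the three-particle sector, $\Pi$ retains only the states $\ket{\{\ell,\ell+1,\ell+2\}}$. They give one state $\ket K$ for each total momentum $K$. On these states $T(z)$ acts as the number
\be
\tau(z,K)=\braket{\emptyset|w|\emptyset}-\braket{\zeta_K|(H_K-z)^{-1}\zeta_K}\,,\qquad \zeta_K=W\ket K\,,
\ee
where $H_K$ is the Hamiltonian at total momentum $K$.

Since $\|\zeta_K\|=\|w\ket\emptyset\|\neq0$, we have $\mathrm{Im}\,\tau<0$ for $\mathrm{Im}\,z>0$. Then $\tau/(\tau-i)$ is a nonzero bounded analytic function on the upper half-plane. Such a function has nonzero boundary values almost everywhere~\cite{Duren}. Together with the bound in Lemma~\ref{l:3}, this shows that $\tau(E+i0,K)$ exists and is nonzero almost everywhere.

Let $\mathcal V_m(k)=\det[e^{i(b-1)k_a}]_{a,b=1}^m$. This Vandermonde determinant vanishes only when two momenta coincide. For $\phi,\phi'\in\mathcal D_3$, Eq.~\eqref{eq:S} becomes
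\be\label{eq:S3}
\braket{\phi'|(S-1)\phi}\propto\int\mathrm dE\,\mathrm dK\;\tau(E+i0,K)\,\overline{\tilde\phi'(E,K)}\,\tilde\phi(E,K)\,,
\ee
with
\be
\tilde\phi(E,K)=\int\mathrm d^3k\;\delta\Bigl(E-\sum_a\varepsilon(k_a)\Bigr)\,\delta\Bigl(K-\sum_ak_a\Bigr)\,\mathcal V_3(k)\,\phi(k)\,.
\ee
Here and below momenta are taken modulo $2\pi$.

Let $k$ and $k'$ be two triples with the same $(E,K)$, each with distinct velocities. Suppose that $\sum_aq(k_a)\neq\sum_aq(k'_a)$. Take for $\phi$ and $\phi'$ antisymmetrised narrow positive bumps around $k$ and $k'$. Then $\tilde\phi$ and $\tilde\phi'$ are both nonzero near $(E,K)$. The left side of \eqref{eq:S3} vanishes, because $\phi$ and $\phi'$ lie in disjoint spectral subspaces of $\Qf$. It still vanishes if $\phi$ is multiplied by any smooth function of total energy and momentum. This forces $\tau(E+i0,K)=0$ almost everywhere on an open set, which is a contradiction.

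Hence $\sum_aq(k_a)$ is constant along the curves of fixed $(E,K)$. With $\varepsilon'_a=\varepsilon'(k_a)$, their tangent is
\be\label{eq:tangent}
(\varepsilon'_2-\varepsilon'_3,\ \varepsilon'_3-\varepsilon'_1,\ \varepsilon'_1-\varepsilon'_2)\,,
\ee
and it must be orthogonal to $(q'(k_1),q'(k_2),q'(k_3))$. Fixing $k_2$ and $k_3$, we see that $q'$ is an affine function of $\varepsilon'$. Periodicity of $q$ removes the constant term, so
\be\label{eq:ab}
q(k)=\alpha+\beta\,\varepsilon(k)\,.
\ee
A charge is determined by its symbol, and Theorem~\ref{th:1} follows.\hfill$\square$

\paragraph{Particle production.}
By \eqref{eq:ab}, the charge $Q-\beta H$ has the constant symbol $\alpha$. Either $\alpha=0$ and $Q=\beta H$, or $S$ commutes with $N$. A single nonzero amplitude that changes the particle number therefore excludes every charge but the energy.

At large $\Delta$ this takes many particles, since energy conservation allows the process $n\to n+2$ only if $\Delta\leq4n+4$. In Sec.~\ref{s:C} we show that the process does occur.

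\begin{lemma}\label{l:5}
Consider the family \eqref{eq:ex}, and let $n=2p+3$ with $p\geq0$. For almost every $\Delta\in[6,4n]$ there are $\phi\in\mathcal D_n$ and $\phi'\in\mathcal D_{n+2}$ such that the coefficient of $\lambda^p\gamma$ in the Taylor series of $\braket{\phi'|S\phi}$ is nonzero.
\end{lemma}

Since $p$ is arbitrary, for almost every $\Delta\geq6$ we can choose $\phi$ and $\phi'$ in this way. By Lemma~\ref{l:3}, the function $\|w\ket\emptyset\|^2\,|\braket{\phi'|S\phi}|^2$ is real-analytic on the connected set $\mathcal B$, and by Lemma~\ref{l:5} it is not identically zero. Wherever it is nonzero, \eqref{eq:ab} holds and $S$ does not commute with $N$. This proves the first part of Theorem~\ref{th:2}.

The zero set of a nonzero real-analytic function has measure zero. The matrix elements of $S$ are pointwise limits of continuous functions of $(\Delta,w)$, so the set where $S$ commutes with $N$ is Borel. Fubini's theorem gives the second part.\hfill$\square$

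\paragraph{Discussion.}
The model \eqref{eq:ex} belongs to the class of \cite{Fagotti}, and at large $\Delta$ it has an operator independent of $H$ that is quasi-conserved for exponentially long times~\cite{ADHH,Gallone}. Theorem~\ref{th:2} shows that, for almost every fixed $(\lambda,\gamma)$ and almost every $\Delta\geq6$, this operator cannot be completed to an exact quasi-local charge.

This applies in particular to the series of \cite{Fagotti}. All its corrections contain $F$ or $F^\dag$ and vanish on one-particle states. Every truncation therefore has the symbol $2\cos k$, which is not a multiple of $\varepsilon$. The series cannot converge to a quasi-local charge, and no resummation can turn it into one. The obstruction first appears in collisions of about $\Delta/4$ particles, so it is not visible in the low orders of the expansion.

Lemma~\ref{l:2} may be of independent interest. Scattering states can be constructed for gapped spin systems under general assumptions, but much less is known about their completeness~\cite{BDN}.

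Our results have three limitations. First, Lemma~\ref{l:1} uses the three-particle structure of $W$, so the mixed-field Ising chain studied numerically in \cite{Fagotti} is not covered. Second, Theorem~\ref{th:2}, unlike Theorem~\ref{th:1}, leaves out a null set of parameters that we have not identified. Third, the decay \eqref{eq:ql} is measured in operator norm. We make no claim about tails that decay arbitrarily slowly, as allowed by the weak locality of \cite{Fagotti}, or about operators that are local only in the Hilbert-Schmidt sense.

\section*{Supplemental material}

\subsection{Resolvent bound and analyticity}\label{s:A}
We prove Lemma~\ref{l:3}. Fix $E_0>0$ and let $z=E+i\eta$, with $E\leq E_0$ and $\eta>0$. We first show that
\be\label{eq:LAP}
\mathcal R(z)=N^{1/2}\Pi(H-z)^{-1}\Pi N^{1/2}
\ee
is bounded by a constant that depends only on $E_0$.

Let $(H-z)\psi=\chi$ with $\chi=\Pi\chi$. Put $\mu=\|N^{-1/2}\chi\|$ and $\rho=\|N^{1/2}\Pi'\psi\|$. Taking the imaginary part of $\braket{\psi|\chi}$ gives $\eta\|\psi\|^2\leq\mu\rho$. Since $\Pi A=\Pi A\Pi'$, we also have $|\braket{\chi|A\psi}|\leq2\mu\rho$. By Lemma~\ref{l:1},
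\be\label{eq:Yres}
\tfrac1{32}\braket{\psi|Y\psi}\leq2\eta\braket{\psi|A\psi}-2\,\mathrm{Im}\braket{\chi|A\psi}\leq8\mu\rho\,.
\ee

Choose an integer $m\geq3E_0$, and split $\psi=\psi_<+\psi_>$ into its parts with $N\leq m$ and $N>m$. For $N\leq m$ we have $N\Pi'\leq m2^mY$. Hence $\rho_<=\|N^{1/2}\Pi'\psi_<\|$ satisfies
\be
\rho_<^2\leq256\,m2^m\mu\rho\,.
\ee
For $N>m$, Eq.~\eqref{eq:HN} gives $H-E\geq N/2$ as a form. The real part of $\braket{\psi_>|(H-z)\psi}=\braket{\psi_>|\chi}$, together with \eqref{eq:Wform}, then yields $\|N^{1/2}\psi_>\|\leq2\mu+2g\rho_<$. Altogether
\be
\rho\leq2\mu+2\rho_<\leq2\mu+32\,(m2^m\mu\rho)^{1/2}\,.
\ee
Since $\rho$ is finite, $\rho/\mu$ is bounded in terms of $m$ alone. This proves the bound on \eqref{eq:LAP}.

By \eqref{eq:Wform}, the operator $\hat W=N^{-1/2}WN^{-1/2}$, set to zero on the vacuum, has norm at most $g$. The bound on $T$ follows from
\be\label{eq:T}
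N^{-1/2}T(z)N^{-1/2}=\hat W-\hat W\mathcal R(z)\hat W\,.
\ee

For $\phi,\phi'\in\mathcal D$ the vectors $W\phi_t$ and $W\phi'_t$ decay rapidly. Duhamel's formula gives
\be
(\Omega_+-\Omega_-)\phi'=i\int\mathrm dt\,e^{iHt}W\phi'_t\,,\qquad
e^{-iHt}\Omega_-\phi=\phi_t-i\int_{-\infty}^t\mathrm dt'\,e^{-iH(t-t')}W\phi_{t'}\,.
\ee
Since $\braket{\phi'|(S-1)\phi}=\braket{(\Omega_+-\Omega_-)\phi'|\Omega_-\phi}$, we obtain
\be\label{eq:Duh}
\braket{\phi'|(S-1)\phi}=-i\int\mathrm dt\braket{\phi'_t|W\phi_t}-\int_{t'<t}\mathrm dt\,\mathrm dt'\braket{W\phi'_t|e^{-iH(t-t')}W\phi_{t'}}\,.
\ee
The integrals converge absolutely. We may therefore insert $e^{-\eta(t-t')}$ in the second one and let $\eta\to0^+$. Plancherel's theorem then gives \eqref{eq:S}.

If $w$ is changed by $\delta w$, the resolvent identity replaces $\mathcal R$ by $\mathcal R\,(1+\delta\hat W\,\mathcal R)^{-1}$. The estimate \eqref{eq:Wform} does not use hermiticity. This expression is thus holomorphic and bounded for complex $\delta w$ in a ball that is independent of $z$. By \eqref{eq:T}, the integrals in \eqref{eq:S} are holomorphic in that ball and bounded uniformly in $\eta$. They converge at its real points as $\eta\to0^+$. By Montel's theorem and the identity theorem they converge locally uniformly, with all their derivatives, to a holomorphic function.\hfill$\square$

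\subsection{Charges as quadratic forms}\label{s:B}
We prove Lemma~\ref{l:4} in five steps.

\emph{Regrouping.}
A sum $\sum_Io_I$ with $\sum_{I\ni x}\|o_I\|<\infty$ has no nontrivial Pauli coefficient exactly when, for every site $x$, the operator $\sum_{I\ni x}o_I$ acts trivially on $x$. The same criterion holds for monomial coefficients, so we can work with monomials.

Let $e_x$ be the partial expectation in the down state at site $x$. It is a contraction that deletes the monomials touching $x$ and preserves the others. We drop the constant term of $Q$ and collect the monomials whose leftmost and rightmost sites are the ends of $J=[x,y]$:
\be
\hat q_J=(1-e_x)(1-e_y)\sum_{I\supseteq J}\Bigl(\prod_{x'\in I\setminus J}e_{x'}\Bigr)q_I\,.
\ee
By \eqref{eq:ql}, $\|\hat q_J\|=O(|J|^{2-s})$. Since $s>4$,
\be
M=\sup_x\sum_{J\ni x}\|\hat q_J\|<\infty\,,
\ee
and the contribution of $|J|>L$ to $M$ tends to zero as $L\to\infty$.

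Each matrix element $\braket{X'|Q|X}$ between finite configurations involves finitely many monomials. Conversely, these elements determine all the monomial coefficients, by induction on $|X|+|X'|$. Conservation of $Q$ gives
\be\label{eq:cons}
\braket{X'|HQ|X}=\braket{X'|QH|X}\,.
\ee
No additive constant appears here, because $H\ket\emptyset=0$.

\emph{The vacuum.}
The function $\chi(X)=\braket{X|Q|\emptyset}$ is bounded by $M$ and vanishes at $X=\emptyset$. By \eqref{eq:cons} it satisfies $H\chi=0$. In row $X$, the absolute values of the entries of $H-\frac\Delta2N$ sum to at most $(2+g)|X|$. Hence $\frac\Delta2\sup|\chi|\leq(2+g)\sup|\chi|$, and $\chi=0$.

The vector $\hat q_J\ket\emptyset$ is the sum of $\chi(X)\ket X$ over the sets $X$ that have the same ends as $J$, so it vanishes. Being Hermitian, $\hat q_J$ is then supported on the states with $N_J=\sum_{x\in J}n_x\geq1$. The Cauchy-Schwarz inequality gives
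\be\label{eq:Qform}
|\braket{\psi'|Q\psi}|\leq\sum_J\|\hat q_J\|\,\|N_J^{1/2}\psi'\|\,\|N_J^{1/2}\psi\|\leq M\,\|N^{1/2}\psi'\|\,\|N^{1/2}\psi\|\,.
\ee

\emph{Time invariance.}
By \eqref{eq:Qform}, Eq.~\eqref{eq:cons} extends to all vectors with a bounded number of particles. Each application of $H$ adds at most $r$ particles. If $\psi$ has at most $n$ particles, then
\be
\|N^{1/2}H^m\psi\|\leq(n+rm)^{1/2}\,\Delta^m\prod_{i=0}^{m-1}(n+ri)\,\|\psi\|\,.
\ee
The power series of $e^{-iHt}\psi$ therefore converges in the norm of $D(N^{1/2})$ for $|t|<1/(r\Delta)$, whatever $n$ is. For such $t$,
\be\label{eq:inv}
\braket{e^{-iHt}\psi'|Q\,e^{-iHt}\psi}=\braket{\psi'|Q\psi}\,.
\ee
By \eqref{eq:HN}, $e^{-iHt}$ is bounded on $D(N^{1/2})$. Thus \eqref{eq:inv} extends to that space by density, and to all $t$ by iteration.

\emph{One particle.}
Let $Q_{x,y}=\braket{\{x\}|Q|\{y\}}$, which is $O(|x-y|^{2-s})$ at large separation. On one-particle states $H=\Hf$, and \eqref{eq:cons} reads
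\be
Q_{x+1,y}+Q_{x-1,y}=Q_{x,y+1}+Q_{x,y-1}\,.
\ee
It follows that $Q_{x+1,y+1}-Q_{x,y}$ is invariant under $(x,y)\to(x-1,y+1)$. This difference tends to zero at large separation, so it vanishes. Hence $Q_{x,y}$ depends only on $x-y$. We define $q(k)$ as its Fourier transform, which is $C^1$ because $s>4$.

\emph{Large times.}
Let $\hat q_J^{\,\rm f}$ be the number-conserving quadratic fermion operator on $J$ that annihilates the vacuum and agrees with $\hat q_J$ between one-particle states. Then $\sum_J\hat q_J^{\,\rm f}=\Qf$. Each $\hat q_J^{\,\rm f}$ obeys the bound used for $\hat q_J$ in \eqref{eq:Qform}, and $\hat q_J-\hat q_J^{\,\rm f}$ vanishes between states with $N_J\leq1$.

Consider $\braket{\phi'_t|(Q-\Qf)\phi_t}$ with $\phi,\phi'\in\mathcal D$. The terms with $|J|>L$ are small for large $L$, uniformly in $t$. The other terms require two particles within distance $L$ in $\phi_t$ or in $\phi'_t$. By the Cauchy-Schwarz inequality their sum tends to zero as $t\to\pm\infty$. Therefore
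\be
\lim_{t\to\pm\infty}\braket{\phi'_t|Q\phi_t}=\braket{\phi'|\Qf\phi}\,.
\ee

The vector $\delta_t=e^{-iHt}\Omega_\pm\phi-\phi_t$ tends to zero as $t\to\pm\infty$, and $\|N\delta_t\|$ is bounded by \eqref{eq:HN}. Hence $\|N^{1/2}\delta_t\|\to0$. Equations \eqref{eq:Qform} and \eqref{eq:inv} now give $\braket{\Omega_\pm\phi'|Q\,\Omega_\pm\phi}=\braket{\phi'|\Qf\phi}$.

The operators $\Omega_\pm$ and their inverses are bounded on $D(N^{1/2})$, by \eqref{eq:HN} and the intertwining relation. Since $\mathcal D$ is dense in that space, \eqref{eq:QQ} follows. If $q=0$, all the matrix elements of $Q$ vanish, and so do all its coefficients.\hfill$\square$

\subsection{Tree amplitudes}\label{s:C}
We prove Lemma~\ref{l:5}. There are $n$ incoming legs with momenta $k$ and $n+2$ outgoing legs with momenta $k'$. We give each leg $a$ a sign $s_a$, equal to $+1$ if it is incoming and $-1$ if it is outgoing. Let $\theta_a$ be its momentum multiplied by $s_a$. Momentum conservation defines the torus $\mathbb T=\{\sum_a\theta_a=0\}$, and energy conservation reads
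\be
\Theta\equiv2\sum_as_a\cos\theta_a=\Delta\,.
\ee

\emph{Reduction to trees.}
By Lemma~\ref{l:3} and \eqref{eq:Duh}, the coefficient of $\lambda^p\gamma$ is
\be\label{eq:Dyson}
\lim_{\eta\to0^+}(-i)^{p+1}\sum\int_{t_0<\dots<t_p}\mathrm d^{p+1}t\;e^{-\eta(t_p-t_0)}\braket{\phi'|O_p(t_p)\cdots O_0(t_0)\phi}\,,
\ee
where $O(t)=e^{i\Hf t}Oe^{-i\Hf t}$. One of the $O_i$ is $U$ and the others are $V$, and the sum runs over the position of $U$. Both operators are even and normal ordered in the fermions. Up to nonzero constants and phases, their vertex functions are $\overline{\mathcal V_3(k')}\,\mathcal V_3(k)$ for $V$ and $\overline{\mathcal V_5(k')}\,\mathcal V_3(k)$ for $U$.

We expand \eqref{eq:Dyson} by Wick's theorem. We choose $\phi$ and $\phi'$ so that no proper nonempty subset of the $\theta_a$ sums to zero on their supports. Then only connected diagrams contribute. The $p+1$ vertices have $3p+3$ annihilation operators, of which $n=2p+3$ act on incoming particles. This leaves $p$ internal lines, so every diagram is a tree and all internal momenta are fixed.

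For a given time ordering, the integral over the overall time gives $\delta(\Theta-\Delta)$. Each other integral gives a denominator equal to the energy imbalance of the vertices that precede some time. On shell this is minus the imbalance of the later vertices, so it can be computed from the group that does not contain $U$. It is then a sum of terms $\pm2\cos(\cdot)$, one for each line entering or leaving that group. Different lines of a tree carry different linear combinations of the $\theta_a$, even up to sign. Hence no denominator vanishes identically on $\mathbb T$.

We choose the supports away from the zeros of the denominators and set $\eta=0$. The time orderings allowed for a given tree fill the region where the $p$ time differences along its lines are positive. Their sum therefore has one denominator for each line.

Cutting a line separates from $U$ a set $B$ of external legs. If $j\geq1$ vertices are cut off, then $|B|=4j+1$ and $\sum_{a\in B}s_a=\pm1$. At least seven legs lie outside $B$. Up to a sign, the denominator of the line is
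\be
D_B=2\sum_{a\in B}s_a\cos\theta_a-2\Bigl(\sum_{a\in B}s_a\Bigr)\cos\Bigl(\sum_{a\in B}\theta_a\Bigr)\,.
\ee
Up to a nonzero constant, \eqref{eq:Dyson} is thus equal to
\be\label{eq:tree}
\int_{\mathbb T}\overline{\phi'(k')}\,\phi(k)\,\delta(\Theta-\Delta)\,\mathcal A_p\,,\qquad
\mathcal A_p=\sum_{\rm trees}\pm\frac{\prod(\text{vertex functions})}{\prod_BD_B}\,.
\ee
The function $\mathcal A_p$ is a ratio of trigonometric polynomials on $\mathbb T$. It is antisymmetric in $k$ and in $k'$, and it does not depend on $\Delta$.

\emph{The trees do not cancel.}
We show by induction that $\mathcal A_p$ is not identically zero. For $p=0$ it is the vertex function of $U$.

For $p\geq1$, let $B_0$ consist of the legs with momenta $k_1,k_2,k'_1,k'_2,k'_3$, and put $\kappa=k'_1+k'_2+k'_3-k_1-k_2$. The trees that contain $D_{B_0}$ are obtained by attaching one vertex $V$ to an outgoing leg $\kappa$ of a tree of order $p-1$. Their other denominators agree with those of the smaller tree when $D_{B_0}=0$. On approaching a point where $D_{B_0}=0$ and every other $D_B$ is nonzero, we therefore have
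\be\label{eq:res}
D_{B_0}\,\mathcal A_p\to c\;\overline{\mathcal V_3(k'_1,k'_2,k'_3)}\;\mathcal V_3(k_1,k_2,\kappa)\;\mathcal A_{p-1}\,,\qquad c\neq0\,.
\ee
It suffices to find such a point where the right side is nonzero.

Choose $k_1,k_2,\kappa$ so that they and $\pi$ are rationally independent, and so that $\mathcal A_{p-1}$ is defined and not identically zero at this value of $\kappa$. By the induction hypothesis, almost every choice has these properties. The three velocities are then distinct, so no component of the tangent \eqref{eq:tangent} vanishes.

Let $(k'_1,k'_2,k'_3)$ be a point close to, but different from, $(k_1,k_2,\kappa)$ on the curve with the same energy and momentum. Then $D_{B_0}=0$, and both determinants in \eqref{eq:res} are nonzero. The sum of any four of the five $\theta_a$ in $B_0$ is one of
\be\label{eq:four}
-\kappa-k_1\,,\quad-\kappa-k_2\,,\quad k'_1-\kappa\,,\quad k'_2-\kappa\,,\quad k'_3-\kappa\,.
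\ee
None of these lies in $\pi\mathbb Z$. For the first four this follows from rational independence and closeness, and the last is small but nonzero.

Keep the five momenta fixed, and let $B\neq B_0$. Since $|B|\geq5$, there is a leg $a\in B\setminus B_0$. Since at least seven legs lie outside $B$, there is a leg $b\notin B\cup B_0$, which we use to enforce momentum conservation. As a function of $\theta_a$,
\be
D_B=\pm2\cos\theta_a\pm2\cos(\theta_a+\vartheta)+\text{const}\,,\qquad\vartheta=\sum_{a'\in B\setminus\{a\}}\theta_{a'}\,.
\ee
This is constant only if $\vartheta\in\pi\mathbb Z$. If $B$ has a second leg outside $B_0$, then $\vartheta$ can be varied freely. Otherwise $B\setminus\{a\}$ consists of four legs of $B_0$, and $\vartheta$ is one of the numbers \eqref{eq:four}. In both cases $D_B$ is not identically zero in the remaining momenta.

For almost every choice of the remaining momenta, $\mathcal A_{p-1}$ and all the $D_B$ with $B\neq B_0$ are therefore nonzero. By \eqref{eq:res}, this completes the induction.

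\emph{The energy shell.}
Let $\mathcal G\subset\mathbb T$ be the set on which the incoming velocities are distinct, the outgoing velocities are distinct, no proper partial sum of the $\theta_a$ vanishes, no denominator vanishes, and $\mathcal A_p\neq0$. Its complement is contained in the zero set of a nonzero trigonometric polynomial. Thus $\mathcal G$ is open and has full measure.

If all momenta are zero, $\Theta=-4$. If $n+1$ outgoing momenta equal $\pi$ and all the others are zero, $\Theta=4n$; this point lies on $\mathbb T$ because $n$ is odd. Hence $\Theta$ takes every value in $[-4,4n]$. By Sard's theorem and the coarea formula, for almost every $\Delta$ in this interval the level set $\Theta=\Delta$ is a smooth hypersurface that meets $\mathcal G$.

Take for $\phi$ and $\phi'$ antisymmetrised narrow positive bumps around a point of the intersection. All permutations contribute equally to \eqref{eq:tree}, and on the bump $\mathcal A_p$ is close to a nonzero constant. The integral is therefore nonzero.\hfill$\square$

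\end{document}
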